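\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vlined,ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\reach}{reach}
\DeclareMathOperator{\vol}{vol}
\newcommand{\OO}{\mathcal O}

\title{A Simpler and Faster Parameterized Algorithm\\ for Directed Feedback Vertex Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Directed Feedback Vertex Set problem (DFVS), we must decide whether all cycles of a directed graph with $n$ vertices and $m$ arcs can be hit by at most $k$ vertices. Xiong and Xiao solved it in $\OO(k!2^{o(k)}(n+m))$ time, using a careful count of the leaves of a search tree and the recursive compression theorem of Lokshtanov, Ramanujan and Saurabh. We give a short proof that uses neither. Apart from the computation of strong components, the only result we quote is the textbook enumeration of important cuts. Our algorithm never guesses a permutation, so a crude count is enough, and this count even gives the running time $2^{\OO(k\log\log k)}(n+m)$.
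\end{abstract}

\section{Introduction}

A \emph{directed feedback vertex set} (dfvs) of a directed graph is a set of vertices that meets every cycle. A \emph{directed feedback arc set} (dfas) is a set of arcs with the same property. The Directed Feedback Vertex Set problem (DFVS), one of Karp's NP-complete problems~\cite{Karp}, asks for a dfvs of size at most $k$. Chen et al.~\cite{CLLOR} solved it in $k!4^kn^{\OO(1)}$ time. Lokshtanov, Ramanujan and Saurabh~\cite{LRS} made the dependence on the input size linear, and Xiong and Xiao~\cite{XX} then obtained $\OO(k!2^{o(k)}(n+m))$. A recent paper~\cite{LSX} lists this as the best known bound and states that the existence of a $2^{o(k\log k)}n^{\OO(1)}$-time algorithm is open.

All these algorithms use compression: they look for an optimal solution while already holding a small dfvs $W$. We use the following variant of the compression problem of~\cite{Book,XX}, and keep the name given to it in~\cite{XX}.

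\begin{problem}[DFAS-V]
Given an integer $k$, a directed graph $G$ that has a dfas of size at most $k$, and a dfvs $W$ of $G$ with $|W|\le 3k+3$, find a minimum dfas of $G$.
\end{problem}

The proof in~\cite{XX} has no room to spare. It needs $|W|\le k+1$, a reduction rule, and a separate treatment of cuts of size one. It classifies search paths by their vertex sequences and cut sizes, estimates the resulting sum in three ranges, and passes to a limit. Linear time is then imported from~\cite{LRS}, where it rests on a technical lemma about sequences of separators. We replace the counting by one sum of bit lengths, and the imported theorem by a short argument that reverses $k+1$ paths.

\begin{theorem}\label{thm:main}
DFVS can be solved deterministically in $2^{\OO(k\log\log k)}(n+m)$ time. In particular, it can be solved in $\OO(k!2^{o(k)}(n+m))$ time.
\end{theorem}

Here is the main idea. Fix an optimal dfas $X$. The earlier algorithms repeatedly take a vertex of $W$ that reaches no other vertex of $W$ in $G-X$, and cut it off with an important cut. All the cuts together can be described with $\OO(k)$ bits. The factor $k!$ arises because each vertex is named separately, with about $\log k$ bits.

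We name only one vertex in every $\log k$. Take a vertex $w\in W$ from which a path of $G-X$ can visit $s\approx\log k$ vertices of $W$, but no more. The set $Q$ of all vertices of $W$ that $w$ reaches can be read from one important cut. This costs a constant number of bits for each vertex of $Q$ and each solution arc involved. The set $Q$ falls into $s$ layers that can be cut off one after another, and specifying the layers takes $\log s$ bits per vertex. Since $|Q|\ge s$, naming $w$ adds only one bit per vertex.

Several ingredients are borrowed. Cutting off the last vertices of $W$ is the method of Chen et al.~\cite{CLLOR}, in the arc form of~\cite{Book}, and interleaving the choice of vertices with the choice of cuts is from~\cite{XX}. Lemma~\ref{lem:name} is the artificial-sink argument behind the anti-isolation lemma (see~\cite{PW,HSW}), which we believe is due to Marx. The recursion of Section~\ref{sec:reduce} follows the plan of~\cite{LRS}, and Lemma~\ref{lem:split} is a variant of their structural lemma. Our proof of it uses path reversal, as in~\cite{CHILP}, and strong components of a residual graph, as in~\cite{PQ}. To our knowledge, this proof and the handling of $W$ in batches are new.

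\section{Preliminaries}

Input graphs have no parallel arcs. We write $\|G\|=|V(G)|+|E(G)|$, and $\tau(G)$ for the minimum size of a dfas of $G$. The \emph{boundary} $\delta_G(R)$ of a vertex set $R$ is the set of arcs with tail in $R$ and head outside $R$. Every vertex is reachable from itself. Strong components can be listed in topological order in linear time~\cite{Tarjan}. Logarithms are binary, and for $k<3$ the expression $2^{\OO(k\log\log k)}$ stands for a constant.

Let $A$ and $B$ be disjoint vertex sets. An \emph{$(A,B)$-region} is a set $R$ with $A\subseteq R\subseteq V(G)\setminus B$ such that every vertex of $R$ is reachable from $A$ in $G[R]$. It is \emph{important} if no $(A,B)$-region $R'\supsetneq R$ has $|\delta_G(R')|\le|\delta_G(R)|$. By taking a maximal such $R'$, we see that every region lies in an important region whose boundary is no larger.

The boundaries of important regions are exactly the important cuts of~\cite{Marx,Book}. A region is recovered from its boundary as the set reachable from $A$ after the boundary is deleted. The standard enumeration theorem therefore reads as follows.

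\begin{theorem}[Theorem 8.36 of~\cite{Book}]\label{thm:imp}
For every integer $p\ge0$, a directed graph $G$ has at most $4^p$ important $(A,B)$-regions with at most $p$ boundary arcs. They can be listed deterministically in $2^{\OO(p)}\|G\|$ time.
\end{theorem}

Thus, when $G$, $A$ and $B$ are known, an important region with $p$ boundary arcs can be specified with $3p+1$ bits. We write $p$ in unary with $p+1$ bits, and the position of the region in the list with $2p$ bits.

\section{Reducing DFVS to DFAS-V}\label{sec:reduce}

To obtain the set $W$, we break the graph into three pieces. Two of them are small, and the third has a smaller optimum.

\begin{lemma}\label{lem:split}
Let $1\le\tau(G)\le k$. In $\OO(k\|G\|)$ time we can find a set $S$ of at most $2k+3$ arcs and vertex-disjoint subgraphs $G_1,G_2,G_3$ of $G$ such that every cycle of $G-S$ lies in one of them,
\[
\|G_1\|,\|G_3\|\le\|G\|/2,\qquad\text{and}\qquad\tau(G_2)<\tau(G).
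\]
\end{lemma}

\begin{proof}
Take a cycle, consisting of an arc $e=(b,a)$ and a path $P$ from $a$ to $b$. Let $\vol(Y)$ be $|Y|$ plus the number of arcs of $G$ with tail in $Y$. We maintain a multigraph $H$, initially $G-e$, and a partition $(V_1,V_2,V_3)$ of $V(G)$, initially $(\emptyset,V(G),\emptyset)$. Throughout, no arc of $H$ goes from $V_j$ to $V_i$ with $i<j$, and
\[
\vol(V_1)\le\|G\|/2<\vol(V_1\cup V_2).
\]
To \emph{shrink} $V_2$, move the strong components of $H[V_2]$ to $V_1$ in topological order, for as long as $\vol(V_1)$ stays at most $\|G\|/2$. The first component that does not fit becomes the new $V_2$, and the later ones go to $V_3$. This keeps both properties and makes $H[V_2]$ strongly connected.

Shrink once. Then repeat the following step $k+1$ times, stopping early if $P$ misses $V_2$:
\begin{quote}
Let $u$ and $v$ be the first and last vertices of $P$ in $V_2$. Reverse the arcs of a path from $u$ to $v$ in $H[V_2]$, and shrink $V_2$.
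\end{quote}
For any vertex set $Y$, a reversal changes $|\delta_H(Y)|$ by at most one, and it lowers $|\delta_H(Y)|$ if $u\in Y$ and $v\notin Y$. At the end no arc of $H$ leaves $V_3$ or $V_2\cup V_3$, so at most $k+1$ arcs of $G-e$ leave each of these sets. Let $S$ consist of these arcs and $e$, and let $G_i=(G-e)[V_i]$. All claims except $\tau(G_2)<\tau(G)$ are now immediate.

Suppose that $\tau(G_2)=\tau(G)$. Then a minimum dfas $X$ of $G$ lies entirely in $G_2$. So $e\notin X$, the path $P$ has an arc in $G_2$, and all $k+1$ steps were performed. Let $Y$ be the set reachable from $a$ in $G-X$. As $V_2$ only shrinks, in every step the parts of $P$ before $u$ and after $v$ avoid $X$. Hence $u\in Y$. Also $v\notin Y$, since otherwise $G-X$ would have a closed walk through $e$. Thus $|\delta_H(Y)|$ was lowered $k+1$ times. Initially it was at most $|X|\le k$, a contradiction.
\end{proof}

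\begin{lemma}\label{lem:reduce}
If DFAS-V can be solved in $2^{\OO(k\log\log k)}(n+m)$ time, then so can DFVS.
\end{lemma}

\begin{proof}
Replace each vertex $v$ of the input by an arc $(v^-,v^+)$, and each arc $(u,v)$ by $(u^+,v^-)$. A dfvs $Z$ of the input gives the dfas $\{(v^-,v^+):v\in Z\}$ of the new graph $G$. Conversely, a dfas $F$ of $G$ gives a dfvs of size at most $|F|$: take each $v$ for which $v^-$ or $v^+$ is the head of an arc of $F$. So we must decide whether $\tau(G)\le k$.

Assume first that $\tau(G)\le k$. We find a minimum dfas recursively. If $G$ is acyclic, return $\emptyset$. Otherwise apply Lemma~\ref{lem:split} and recursively find a minimum dfas $F_i$ of each $G_i$. Put $\tau_i=\tau(G_i)$. By disjointness, $\tau_1+\tau_2+\tau_3\le\tau(G)$. Hence $S\cup F_1\cup F_2\cup F_3$ is a dfas with at most $3k+3$ arcs, and their tails form a dfvs $W$. Solve DFAS-V on $(G,W,k)$.

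We claim that the non-acyclic graphs in this recursion have total size at most $2\tau(G)\|G\|$. This is clear if $G$ is acyclic. Otherwise, by induction on $\|G\|$, the total is at most
\[
\|G\|+\sum_{i=1}^3 2\tau_i\|G_i\|\le(1+\tau_1+2\tau_2+\tau_3)\|G\|\le(1+\tau(G)+\tau_2)\|G\|\le2\tau(G)\|G\|.
\]
Charging calls on acyclic graphs to their parents, we get the running time $2^{\OO(k\log\log k)}\|G\|$.

On an arbitrary input, run this procedure for as many steps as that bound allows. Answer yes exactly when it has returned a dfas of size at most $k$.
\end{proof}

\section{Solving DFAS-V}

Let $(G,W,k)$ be an instance of DFAS-V. We use two auxiliary graphs.
\begin{itemize}
\item In $G^\circ$, each $w\in W$ gets a twin $w'$, and all arcs entering $w$ are redirected to $w'$. Let $W'$ be the set of twins. The graph $G^\circ$ is acyclic, and we identify its arcs with those of $G$.
\item In $G^+$, we add to $G$ a new vertex $z$ and an arc $(w,z)$ for each $w\in W$.
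\end{itemize}
For $R\subseteq V(G)$, write $\partial R=\delta_{G^\circ}(R)$. These are the arcs of $G$ with tail in $R$ and head outside $R$ or in $W$.

\begin{observation}\label{obs:cycle}
Every cycle of $G$ that meets $R$ contains an arc of $\partial R$.
\end{observation}

\begin{proof}
Either the cycle leaves $R$, or it stays in $R$ and enters a vertex of $W$.
\end{proof}

For the analysis we single out one solution. Number the arcs $e_1,\dots,e_m$ by a topological order of their tails in $G^\circ$, so that indices increase along every path of $G^\circ$. Give $e_i$ the weight $1+2^{-i}$. The lightest dfas is unique and has minimum size. When we delete vertices from $G$, we delete them from $W$ too, and the surviving arcs keep their indices and weights.

Let $X$ be the lightest dfas of $G$, and let $\reach(A)$ be the set reachable from $A$ in $G-X$. The \emph{height} of $w\in W$ is the largest number of vertices of $W$ on a path of $G-X$ starting at $w$. The first lemma shows how to cut off vertices of height one.

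\begin{lemma}\label{lem:peel}
Let $L\subseteq W$ be a nonempty set of vertices of height one, let $R=\reach(L)$, and let $X_0=X\cap E(G-R)$. Then $R$ is an important $(L,W')$-region of $G^\circ$, the set $X$ is the disjoint union of $\partial R$ and $X_0$, and $X_0$ is the lightest dfas of $G-R$.
\end{lemma}

\begin{proof}
An arc of $G-X$ with tail in $R$ has its head in $R$. This head is not in $W$, because the vertices of $L$ have height one. Hence $R$ is an $(L,W')$-region of $G^\circ$, and $X$ contains the disjoint sets $\partial R$ and $X_0$. By Observation~\ref{obs:cycle}, adding $\partial R$ to any dfas of $G-R$ gives a dfas of $G$. Since $X$ is lightest, $X=\partial R\cup X_0$ and $X_0$ is lightest in $G-R$.

Suppose that an $(L,W')$-region $R'\supsetneq R$ has $|\partial R'|\le|\partial R|$. Every vertex of $R'\setminus R$ is reached from $L$ by a path in $G^\circ[R']$, and such a path uses an arc of $\partial R\setminus\partial R'$. So this set of arcs is nonempty. Moreover, each arc of $\partial R'\setminus\partial R$ has its tail in $R'\setminus R$, and thus has a larger index than some arc of $\partial R\setminus\partial R'$. The smallest index on which the two sets differ therefore belongs to $\partial R$. Together with $|\partial R'|\le|\partial R|$, this shows that $\partial R'$ is lighter than $\partial R$. By Observation~\ref{obs:cycle}, $\partial R'\cup X_0$ is a dfas of $G$ lighter than $X$, a contradiction.
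\end{proof}

The second lemma shows how one vertex of $W$ helps to identify all those that it reaches.

\begin{lemma}\label{lem:name}
Let $w\in W$, $U=\reach(\{w\})$ and $Q=U\cap W$. Then $G^+$ has an important $(\{w\},\{z\})$-region $U'\supseteq Q$ with
\[
|U'\cap W|\le|\delta_{G^+}(U')|\le|\delta_G(U)|+|Q|.
\]
\end{lemma}

\begin{proof}
The set $U$ is a $(\{w\},\{z\})$-region of $G^+$ with $|\delta_G(U)|+|Q|$ boundary arcs. Take an important region $U'\supseteq U$ whose boundary is no larger. Each vertex of $U'\cap W$ contributes its arc to $z$ to that boundary.
\end{proof}

Put $s=\lceil\log(3k+3)\rceil$. Algorithm~\ref{alg} is written with guesses, which it reads from a bit string; we will try all short strings. The notations $G^\circ$, $G^+$, $W'$ and $\partial$ always refer to the current $G$ and $W$. In Step~8 we have $R\cap W=L_i$, since no arc of $G^\circ$ enters $W$. Every run that finishes returns a dfas: apply Observation~\ref{obs:cycle} at the first moment when a given cycle loses a vertex.

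\begin{algorithm}[t]
\DontPrintSemicolon
\caption{DFAS-V$(G,W,k)$}\label{alg}
\KwIn{An instance $(G,W,k)$ of DFAS-V, and a bit string supplying the guesses.}
\KwOut{A dfas $F$ of $G$.}
$F:=\emptyset$\;
\While{$W\ne\emptyset$}{
  \textbf{either} set $Q:=W$\;
  \textbf{or} guess $w\in W$, an important $(\{w\},\{z\})$-region $U'$ of $G^+$, and $Q\subseteq U'\cap W$\;
  guess a partition of $Q$ into possibly empty layers $L_1,\dots,L_s$\;
  \For{$i=1,\dots,s$ with $L_i\ne\emptyset$}{
    guess an important $(L_i,W')$-region $R$ of $G^\circ$\;
    $F:=F\cup\partial R$;\quad $G:=G-R$;\quad $W:=W\setminus L_i$\;
  }
}
\Return{$F$}\;
\end{algorithm}

\subsection{The Analysis}

Call one pass through the \textbf{while} loop a \emph{round}.

\begin{lemma}\label{lem:bits}
Some run of Algorithm~\ref{alg} returns the lightest dfas and reads at most
\[
\ell=7k+(8+\lceil\log s\rceil)(3k+3)
\]
bits. Every region guessed in this run has at most $4k+3$ boundary arcs.
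\end{lemma}

\begin{proof}
We maintain the following invariant: the lightest dfas of the input is the disjoint union of $F$ and the lightest dfas $X$ of the current graph. When $W$ becomes empty, so does $X$, and $F$ is the desired output.

Consider a round, with heights, $\reach$ and $\delta_G$ taken at its start. If some $w\in W$ has height exactly $s$, let $U=\reach(\{w\})$ and use Step~4. Otherwise let $U=\reach(W)$ and use Step~3. In both cases choose $Q=U\cap W$; in the first case Lemma~\ref{lem:name} makes this possible.

A vertex of height $i$ reaches no other vertex of height at least $i$, and if $i>1$ it reaches one of height $i-1$. So in both cases all heights in $Q$ are at most $s$, and in the first case $|Q|\ge s$. Let $L_i$ consist of the vertices of $Q$ of height $i$.

Suppose inductively that, when we come to $L_i$, the round has deleted exactly $\reach(L_1\cup\dots\cup L_{i-1})$. No arc of $G-X$ leaves this set, so reachability among the surviving vertices is unchanged. The vertices of $L_i$ have survived. All other vertices of $W$ that they reached belonged to earlier layers, so they now have height one. By Lemma~\ref{lem:peel}, Step~7 can choose the surviving part of $\reach(L_i)$, and this preserves the invariant.

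The round therefore deletes exactly $\reach(Q)=U$. Let $q=|Q|\ge1$, and let $x$ be the number of arcs that the round adds to $F$. Every arc of $\delta_G(U)$ belongs to $X$ and disappears during the round, so by the invariant it is added to $F$. Thus $|\delta_G(U)|\le x$. By Lemma~\ref{lem:name}, the region $U'$ has at most $x+q$ boundary arcs and contains at most $x+q$ vertices of $W$. The guesses of the round have the following costs.
\begin{center}
\begin{tabular}{ll}
\hline
Guess & Number of bits, at most\\
\hline
Step 3 or Step 4 & $1$\\
the vertex $w$ (only in Step 4, where $s\le q$) & $q$\\
the region $U'$ & $3(x+q)+1$\\
the subset $Q$ of $U'\cap W$ & $x+q$\\
the layers & $q\lceil\log s\rceil$\\
the regions of the at most $q$ nonempty layers & $3x+q$\\
\hline
\end{tabular}
\end{center}
The sum is at most $7x+(8+\lceil\log s\rceil)q$. Over all rounds, the values $x$ add up to at most $k$, and the values $q$ to at most $3k+3$. Both claims follow.
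\end{proof}

\begin{theorem}\label{thm:dfasv}
DFAS-V can be solved in $2^{\OO(k\log\log k)}(n+m)$ time.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg} on all $2^\ell=2^{\OO(k\log\log k)}$ strings of length $\ell$. Abandon a run if it exhausts its string, makes an invalid guess, or asks for a region with more than $4k+3$ boundary arcs. Every round and every guess of a region reads at least one bit, so by Theorem~\ref{thm:imp} each run takes $2^{\OO(k)}(n+m)$ time. Return the smallest dfas found. It is a minimum dfas by Lemma~\ref{lem:bits}.
\end{proof}

Lemma~\ref{lem:reduce} and Theorem~\ref{thm:dfasv} give the first bound of Theorem~\ref{thm:main}. The second follows because $k!\ge(k/e)^k$.

\section{Conclusion}

Two observations give a short proof of the $\OO(k!2^{o(k)}(n+m))$ bound for DFVS. One important cut locates a whole batch of vertices of $W$, so their order need not be guessed one vertex at a time. Reversing $k+1$ paths splits the graph well enough for a linear-time recursion. The same proof gives the bound $2^{\OO(k\log\log k)}(n+m)$. Apart from the layers, all guesses of the algorithm fit into $\OO(k)$ bits. We leave open whether DFVS can be solved in $2^{\OO(k)}n^{\OO(1)}$ time.

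\end{document}
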